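\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.5in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\calC}{\mathcal C}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calM}{\mathcal M}
\newcommand{\ii}{\mathrm i}
\newcommand{\homb}{\overline{\hom}}
\newcommand{\from}{\colon}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The Thurston compactification of the stability manifold in type $A$}
\author{Claude}
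\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the 2-Calabi--Yau category of the $A_n$ quiver.
We show that the masses of spherical objects embed the projectivised space of stability conditions in an infinite projective space.
The closure of the image is a closed ball, and the spherical objects are dense in its boundary sphere.
This establishes in every rank the Thurston compactification proposed by Bapat, Deopurkar, and Licata, with one correction: for $n \geq 3$, the stability conditions are dense in the interior of the ball but do not fill it.
The proof rests on a rigidity theorem for discs tiled by pseudo-triangles.
\end{abstract}

\maketitle

\section{Introduction}
A Bridgeland stability condition assigns a mass to each object of a triangulated category.
What do the masses converge to as the stability condition degenerates?
For hyperbolic metrics on a surface and lengths of simple closed curves, the answer is due to Thurston: the limits form a sphere, which closes up Teichm\"uller space to a ball \cite{flp}.
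In this paper, we answer the categorical question for 2-Calabi--Yau categories of type $A$.

Let $\calC$ be the 2-Calabi--Yau category of a connected quiver, and let $S$ be its set of spherical objects up to shift.
For $ADE$ quivers, Bapat, Deopurkar, and Licata use phase reduction to show that $S$ is a single braid group orbit and that $\Stab(\calC)$ is connected \cite{bdl:spherical}.
Thus $S$ and $\Stab(\calC)/\C$ are natural analogues of the set of curves and of Teichm\"uller space.
The \emph{mass} $m_\tau(Y)$ of an object $Y$ is the sum of $|Z(A)|$ over its Harder--Narasimhan factors $A$.
Masses define a map
\[ m \from \Stab(\calC)/\C \to \mathbb P^S = (\R^S \setminus 0)/\R^\times, \]
where $\R^S$ has the product topology.
We write $M$ for the image and $\overline M$ for its closure.
A spherical object $X$ also defines a point $\homb(X)$ of $\mathbb P^S$, whose coordinate at $Y$ is $\dim\Hom^*(X,Y)$ for $Y \neq X$ and $0$ for $Y = X$.

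In \cite{bdl:thurston}, the same authors propose $\overline M$ as a Thurston compactification.
By analogy with surfaces, one expects that $m$ is an embedding, that $\overline M$ is a closed ball with interior $M$, and that the points $\homb(X)$ are dense in its boundary.
They give criteria for injectivity and pre-compactness, and work out the quivers $A_2$ and $\widehat A_1$.
Later work treats a $q$-deformation of the $A_2$ case \cite{bbl}, curves \cite{kko}, and generic analytic K3 surfaces \cite{deo}.
For $A_n$, the paper \cite{bdl:sphere} builds a piecewise-linear sphere out of the Harder--Narasimhan filtrations of spherical objects.
To our knowledge, the topology of $\overline M$ has not been determined for any quiver with more than two vertices.

Our first result determines it for every $A_n$.
\begin{theorem}\label{thm:ball}
Let $\calC$ be the 2-Calabi--Yau category of type $A_n$, with $n \geq 2$.
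\begin{enumerate}
\item The map $m$ is a homeomorphism onto $M$.
\item The space $\overline M$ is a closed ball of dimension $2n-2$.
\item The boundary sphere of $\overline M$ is the closure of $\homb(S)$.
It is the space of projective measured laminations on the disc with $n+1$ punctures.
\end{enumerate}
\end{theorem}
In the main text, Theorem~\ref{thm:ball} is Corollary~\ref{cor:ball}.

Our second result says that the remaining expectation fails as soon as $n \geq 3$.
\begin{theorem}\label{thm:slits}
The set $M$ is open and dense in the interior of the ball $\overline M$.
It is the whole interior if and only if $n = 2$.
In particular, for $n \geq 3$ the spherical objects are not dense in $\overline M \setminus M$.
\end{theorem}
In the main text, Theorem~\ref{thm:slits} is Corollary~\ref{cor:slits}, which also describes the extra interior points.

We briefly describe the proof.
A stability condition is a marked configuration of $n+1$ points in the plane, a spherical object is an arc between two of the points, and the mass is the length of the arc when pulled tight (Section~\ref{sec:background}).
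Fix a triangulation of the marked disc.
When its edges are pulled tight, the triangles become pseudo-triangles with tails.
Our key result (Section~\ref{sec:rigidity}) is that the shapes of all these triangles are determined by the lengths of their sides.
To prove it, we subtract one tiling from another and compute the signed area of the difference.
Every triangle contributes a non-negative amount, while the total is non-positive by Wirtinger's inequality.
The argument applies to degenerate tilings as well.
It therefore gives global linear coordinates on the closure of the space of length functions, and these identify the closure with a half-space (Section~\ref{sec:coordinates}).
In the last section (Section~\ref{sec:applications}), we determine what is lost when only the masses of spherical objects are recorded, and deduce the two theorems.

Several ideas come from elsewhere.
The description of stability conditions by planar configurations is due to Thomas \cite{tho}, and pseudo-triangles enter the subject in \cite{bdl:sphere}.
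Our coordinates are a Euclidean version of Thurston's shear coordinates \cite{thu}.
The infinitesimal rigidity of pseudo-triangulations is well known \cite{rss,os}; we need a global statement that survives degeneration.
The sign of the Jacobian of a difference of two maps is exploited by Iwaniec, Kovalev, and Onninen in their study of the Hopf equation \cite{iko}.
Our degenerate limits resemble the mixed structures of Duchin, Leininger, and Rafi \cite{dlr} and the stability conditions with massless objects of \cite{bppw}.

We stress that the proof uses the planar model throughout.
We do not determine $\overline M$ in types $D$ and $E$.

\section{Background on arcs, masses, and laminations}\label{sec:background}
Set $N = n+1 \geq 3$, and let $D$ be a closed disc with $N$ marked points in its interior.
An \emph{arc} is an isotopy class of essential simple paths between marked points; we allow loops.
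Let $\calS$ be the set of arcs with distinct ends.
A \emph{curve} is an isotopy class of simple closed curves enclosing at least two marked points; the boundary $\partial$ is a curve.
For $a \in \calS$, let $c_a$ be the boundary of a small neighbourhood of $a$.
We write $\iota$ for the geometric intersection number.

Let $\calT$ be the space of orientation-preserving homeomorphisms from the interior of $D$ to $\C$, up to isotopy relative to the marked points and up to rigid motions of $\C$.
It is a manifold of dimension $2N-3$.
For $\tau \in \calT$ and an arc or curve $\gamma$, let $\ell_\tau(\gamma)$ be the infimum of the Euclidean lengths of its representatives.
It depends continuously on $\tau$, and $\ell_\tau(\partial)$ is the perimeter of the convex hull of the marked points.

Let $X_\tau$ be the metric completion of the universal cover of the complement of the marked points in $\C$.
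It is flat apart from cone points of infinite angle, and is CAT(0) \cite[Chapter II.5]{bh}.
The length $\ell_\tau(\gamma)$ is realised by a geodesic in $X_\tau$, whose image in $\C$ is the \emph{taut} representative of $\gamma$.
A taut path crosses each line missing the marked points minimally.
So Crofton's formula reads
\begin{equation}\label{eqn:crofton}
\ell_\tau(\gamma) = \frac12\int_0^\pi\!\!\int_\R \iota\big(\gamma, \{\Im(e^{\ii\theta}z) = h\}\big)\,dh\,d\theta .
\end{equation}

\begin{lemma}\label{lem:lengths}
The restriction of $\ell_\tau$ to $\calS$ determines $\tau$.
If $t_c$ is the Dehn twist in a curve $c$, then for $a \in \calS$ and $k \geq 0$ we have
\begin{equation}\label{eqn:twist}
\big|\ell_\tau(t_c^k a) - k\,\iota(a,c)\,\ell_\tau(c)\big| \leq \ell_\tau(a).
\end{equation}
\end{lemma}
\begin{proof}
The distance between two marked points is the least length of an arc joining them.
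If the segment between them contains no other marked point, then it is the only arc of this length.
So $\ell_\tau|_\calS$ determines all distances and the isotopy classes of these segments.
The segments include a triangulation of the convex hull, or a chain through all the points if they are collinear.
This determines $\tau$.
With $\ell_\tau$ replaced by the intersection number with a line, \eqref{eqn:twist} is the usual estimate for Dehn twists \cite[Appendix A]{flp}.
Now integrate using \eqref{eqn:crofton}.
\end{proof}

Let $\calC$ be the 2-Calabi--Yau category of type $A_n$, with standard spherical objects $P_1, \dots, P_n$.
We use the following two facts.

First, $\Stab(\calC)$ is the universal cover of the space of unordered configurations of $N$ distinct points of $\C$ with sum zero, equivariantly for the braid group \cite{tho,bri}, \cite[Theorem 1.2]{bdl:spherical}.
A configuration with $\Im z_0 < \dots < \Im z_n$, marked so that the standard arcs are straight, corresponds to the stability condition with the standard heart and $Z(P_j) = z_j - z_{j-1}$.
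Hence $\Stab(\calC)$ modulo rotation is $\calT$, and $\Stab(\calC)/\C = \calT/\R_{>0}$.

Second, Khovanov and Seidel \cite{ks} equivariantly attach a spherical object $Y_a$ to each $a \in \calS$.
The number of copies of $P_j$ in its minimal complex is the intersection number of $a$ with a horizontal line between $z_{j-1}$ and $z_j$, and $\dim\Hom^*(Y_a,Y_b) = \iota(c_a,b)$ for $a \neq b$.
By \cite[Theorem 1.1]{bdl:spherical}, the map $a \mapsto Y_a$ identifies $\calS$ with $S$.
Thus $\homb(Y_a) = \iota(c_a,-)$.

The following is known (see \cite{tho,bdl:sphere}); we include a short proof.
\begin{proposition}\label{prop:mass}
We have $m_\tau(Y_a) = \ell_\tau(a)$.
\end{proposition}
\begin{proof}
Let $A$ range over the Harder--Narasimhan factors of $Y_a$.
For almost every $\theta$, rotating by $\theta$ gives the marked points distinct imaginary parts.
By equivariance, we may suppose that the rotated stability condition has the standard heart.
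The composition factors of the cohomology objects of $Y_a$ are then the terms of its minimal complex.
Therefore $\sum_A |\Im(e^{\ii\theta}Z(A))|$ is the inner integral in \eqref{eqn:crofton}.
Integrating over $\theta$ gives the result.
\end{proof}

We now fix coordinates for laminations.
Call a loop \emph{maximal} if it encloses all the marked points other than its base.
Choose a maximal loop $e_0$, based at $p$, and triangulate the monogon it bounds by arcs in $\calS$.
Together with $e_0$, this gives $3N-4$ \emph{inner edges}.
Choose $y \in \partial D$, and cut the remaining annulus into two triangles $(e_0,e_+,e_-)$ and $(e_+,e_-,\partial)$ by edges $e_\pm$ from $p$ to $y$.
We label them so that $e_+$ is $e_-$ followed by a counterclockwise turn around $\partial$.
Call the resulting triangulation $T$.

Let $E$ be the space of real functions on the inner edges, modulo the functions of the form $qq' \mapsto w_q + w_{q'}$, where $w$ is a function on the marked points.
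Set
\[ H = E \times \R_{\geq 0}. \]
It is a half-space of dimension $2N-3$.

Given $(x,P) \in H$, represent $x$ by a function using large $w$, and give $e_+$, $e_-$, $\partial$ the weights $R$, $R-P$, $P$, with $R$ large.
The weights satisfy the triangle inequalities.
So they define a measured lamination, with a band of leaves around each corner of each triangle.
A corner with adjacent weights $a,b$ and opposite weight $c$ carries a band of width $(a+b-c)/2$.
Discard the closed leaves parallel to $\partial$ or to a marked point, and allow the ends of leaves to slide along $\partial D$.
This identifies $H$ with the space of measured laminations whose leaves may end on $\partial D$; see \cite{flp,fg}.

The coordinate $P$ is the intersection number with $\partial$.
We call the laminations with $P = 0$ \emph{compact}.
They are determined by their intersection numbers with curves, and hence with $\calS$.
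The multiples of the curves $c_a$ are dense among them, since weighted curves are dense and $t_c^k c_a$ tends projectively to $c$ when $\iota(a,c) > 0$.

Let $G \subset H$ be the set of laminations having positive intersection number with every curve.
These are the weighted filling systems of disjoint paths with ends on $\partial D$.
The set $G$ is connected, because any two maximal systems are related by flips \cite{har,hat}.
It is also dense.
Indeed, for each curve $c$ the locus $\iota(-,c) = 0$ is closed and nowhere dense, as one sees in Dehn--Thurston coordinates.

\section{Rigidity of tilings by pseudo-triangles}\label{sec:rigidity}
The goal of this section is to show that a tiling by taut triangles is determined by its edge lengths.

A \emph{pseudo-triangle} is a simple polygon in $\C$ with exactly three interior angles less than $\pi$, called its corners.
A \emph{tailed triangle} $\Delta$ is either a tripod, or a pseudo-triangle with a segment attached at each corner.
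Segments of length zero are allowed.
With its length metric $d$, it is a CAT(0) space.
Its \emph{vertices} $A_1,A_2,A_3$ are the free ends of the three segments, numbered counterclockwise, and its \emph{sides} are the geodesics between them.
The \emph{tail} at $A_i$ is the common initial segment of the two sides at $A_i$.
A \emph{development} of $\Delta$ is a 1-Lipschitz map $z \from \Delta \to \C$ that restricts to the inclusion on the pseudo-triangle, if there is one.
Note that a development may bend or shrink the tails.

For $\{i,j,k\} = \{1,2,3\}$, set
\[ r_i = \tfrac12\big(d(A_i,A_j) + d(A_i,A_k) - d(A_j,A_k)\big), \qquad f_i = d(A_i,-) - r_i. \]
Then $f_i + f_j \geq 0$, with equality exactly on the side $A_iA_j$.
Let $\sigma$ be the minimum of $\max(f_1,f_2,f_3)$.
We have $\sigma \geq 0$, with equality exactly when $\Delta$ is a tripod.
For $0 \leq s \leq \sigma$, let $b_k(s)$ be the point of the convex set $\{f_i \leq s,\ f_j \leq s\}$ nearest to $A_k$.

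\begin{lemma}\label{lem:bisector}
Each $b_k$ is a continuous semi-algebraic path, starting on the side $A_iA_j$, along which $f_i = f_j = s$.
The three paths end at the same point.
If $(i,j,k)$ is a cyclic permutation and $0 < s < \sigma$, then the last segment of the geodesic from $A_i$ to $b_k(s)$ turns counterclockwise at a positive rate as $s$ increases, and that from $A_j$ turns clockwise.
\end{lemma}
\begin{proof}
We may assume $\sigma > 0$.
The convex sets vary continuously with $s$, nearest points are unique, and the $f_i$ are semi-algebraic.
So $b_k$ is continuous and semi-algebraic.
Each $b_k(\sigma)$ minimises $\max(f_1,f_2,f_3)$, and the minimiser is unique because balls are strictly convex.

Let $s < \sigma$ and $b = b_k(s)$.
Then $f_k(b) > s$.
If $f_j(b) < s$, then $b$ is the point of the ball $\{f_i \leq s\}$ nearest to $A_k$, which gives $f_k(b) \leq 0$.
This is a contradiction.
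So $f_j(b) = s$, and likewise $f_i(b) = s$.

If also $s > 0$, then all three functions are positive at $b$.
Hence $b$ lies on no side, and is interior to the pseudo-triangle.
The functions $f_i$ are $C^1$ there; let $u_i$ be their unit gradients at $b$.
No two of these are opposite, since $b$ lies on no side.
By Lagrange multipliers, $-u_k$ is a non-negative combination of $u_i$ and $u_j$.
It follows that both coefficients are positive and that the three vectors are distinct.
The geodesics from $b$ to the three vertices are therefore disjoint, so $u_i,u_j,u_k$ are in counterclockwise order.
Hence $\det(u_i,u_j) > 0$.
Differentiating $f_i = f_j = s$ shows that the velocity of $b_k$ is a positive multiple of $u_i + u_j$.
This gives the last assertion.
\end{proof}

For a closed Lipschitz path $\zeta$ in $\C$, let $\Area(\zeta) = \frac12\oint\Im(\bar\zeta\,d\zeta)$ be its signed area.
The following is the main estimate.

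\begin{proposition}\label{prop:local}
Let $\Delta$ and $\Delta'$ be tailed triangles with the same side lengths, and let $z$ and $z'$ be developments.
Identify corresponding sides by arc length.
Then the path $z - z'$ around the three sides satisfies
\[ \Area(z-z') \geq 0. \]
If equality holds, then $\Delta$ and $\Delta'$ are isometric by a map that matches the vertices.
\end{proposition}
\begin{proof}
We use primes for the data attached to $\Delta'$; note that $r_i' = r_i$.
Fix $s_0 > \max(\sigma,\sigma')$, and extend each $b_k$ to be constant for $s \geq \sigma$.
Set
\[ \Omega_i = \{(t,s) \mid 0 \leq s \leq s_0,\ 0 \leq t \leq r_i + s\}. \]
For $k \neq i$, define the \emph{fan} $F_{ik} \from \Omega_i \to \Delta$ as follows.
The path $t \mapsto F_{ik}(t,s)$ runs at unit speed along the geodesic from $A_i$ to $b_k(s)$, and stays at $b_k(s)$ once it arrives.
Define $F'_{ik} \from \Omega_i \to \Delta'$ in the same way.
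The paths $b_k$ and $b_k'$ have finite length, so after a change of the variable $s$ all the fans are Lipschitz.

Orient the domain of $F_{ik}$ by $dt \wedge ds$ if $(i,j,k)$ is cyclic, and oppositely otherwise.
Consider its four edges.
The edge $t = 0$ maps to a point.
The edge $t = r_i + s$ maps to $b_k$, and cancels with an edge of $F_{jk}$.
The edge $s = s_0$ cancels with an edge of $F_{ij}$.
The six edges $s = 0$ make up the three sides.
The same cancellations occur for $\Delta'$, with the same parameters.
By Green's theorem, $\Area(z-z')$ is thus the sum over the six fans of the integral of the Jacobian of
\[ \zeta = z \circ F - z' \circ F'. \]

We treat a positively oriented fan; the others are mirror images.
Cut $[0,\sigma]$ into finitely many intervals, on each of which the last segment of the geodesic to $b_k(s)$ starts at a fixed vertex $v$ of the polygon.
Let $t_0 = d(A_i,v)$.
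For $t \leq t_0$, the fan does not depend on $s$.
For $t \geq t_0$, Lemma~\ref{lem:bisector} gives
\[ z \circ F(t,s) = v + (t-t_0)e^{\ii\theta(s)}, \qquad d\theta/ds > 0. \]
For $s > \sigma$, the fan again does not depend on $s$.
So almost everywhere we have
\[ \partial_t(z \circ F) = u, \qquad \partial_s(z \circ F) = \ii\nu u, \]
where $|u| \leq 1$ and $\nu \geq 0$, and where $|u| = 1$ whenever $\nu > 0$.
The same holds for $\Delta'$.
The Jacobian of $\zeta$ is therefore
\begin{equation}\label{eqn:jacobian}
\Re\big((\bar u - \bar u')(\nu u - \nu' u')\big) = (\nu+\nu')\big(1 - \Re(\bar u u')\big) \geq 0.
\end{equation}
This proves the inequality.

Now suppose that equality holds.
By \eqref{eqn:jacobian}, in every fan we have $u = u'$ almost everywhere on the set where $\nu + \nu' > 0$.
If $\sigma > \sigma'$, then for $\sigma' < s < \sigma$ and $t$ close to $r_i + s$ we have $\nu > 0$ and $u' = 0$, which is impossible.
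By symmetry, $\sigma = \sigma'$.
If this number is zero, then both triangles are tripods and we are done.

Otherwise, consider an interval of $s$ on which both $t_0$ and $t_0'$ are constant.
We have $\partial_s\zeta = 0$ for $t < \min(t_0,t_0')$ and $\partial_t\zeta = 0$ for $t > \min(t_0,t_0')$.
Hence $\zeta$ does not depend on $s$.
The two fans at $A_i$ agree along $s = s_0$, so $\zeta$ is the same function of $t$ on both.

For $t \leq r_i$, let $a(t)$ and $\tilde a(t)$ be the points at distance $t$ from $A_i$ on the two sides at $A_i$.
We have just shown that $z(a(t)) - z(\tilde a(t))$ is the same for both triangles.
It vanishes exactly when $a(t)$ lies in the tail.
So corresponding tails have equal lengths.
For $t$ beyond the tail, the difference is non-zero, so $\nu(t,s) > 0$ for a set of $s$ of positive measure in one of the two fans.
This gives $\partial_t\zeta = 0$.
We conclude that $z - z'$ is constant along the boundary of the pseudo-triangle.
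The two pseudo-triangles are thus translates of each other.
\end{proof}

Convex polygons satisfy the opposite inequality.
We allow a convex polygon to be a segment, traversed twice, or a point.

\begin{lemma}\label{lem:convex}
Let $z$ and $z'$ be counterclockwise arc length parametrisations of convex polygons with the same perimeter.
After rotating $z'$ by a suitable angle, we have $\Area(z-z') \leq 0$.
\end{lemma}
\begin{proof}
We may assume that the perimeter is positive.
Write $dz = e^{\ii\theta}ds$ and $dz' = e^{\ii\theta'}ds$, where $\theta$ and $\theta'$ are non-decreasing step functions that gain $2\pi$ in each period.
Then
\[ d(z-z') = 2\ii\sin\Big(\frac{\theta-\theta'}{2}\Big)e^{\ii\beta}\,ds, \qquad \beta = \frac{\theta+\theta'}{2}. \]
Adding $2\pi$ to $\theta'$ changes the sign of the sine.
So we can rotate $z'$ to make its integral zero.
Then $z - z'$ is a closed polygon with consecutive edges $\ii a_je^{\ii\beta_j}$, where the $\beta_j$ increase once around the circle and the real numbers $a_j$ sum to zero.
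Since the polygon closes up, there is a $2\pi$-periodic function $h$ with $h'' + h = \sum a_j\delta_{\beta_j}$.
Up to translation, the polygon is traced by $(h + \ii h')e^{\ii\beta}$.
Its signed area is
\[ \frac12\sum a_jh(\beta_j) = \frac12\int_0^{2\pi}(h^2 - h'^2)\,d\beta. \]
We have $\int h = \sum a_j = 0$, so this is non-positive by Wirtinger's inequality.
\end{proof}

A \emph{flat model} assigns a length to each edge of $T$, and a developed tailed triangle with these side lengths to each oriented triangle of $T$.
We require that the developments agree along the edges, and that along the edge $\partial$ they give a counterclockwise arc length parametrisation of a convex polygon.

\begin{theorem}[Rigidity]\label{thm:rigidity}
If two flat models have the same edge lengths, then their corresponding triangles are isometric by maps that match the vertices.
\end{theorem}
\begin{proof}
Rotate the second model as in Lemma~\ref{lem:convex}.
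The sum of $\Area(z-z')$ over the triangles of $T$ equals $\Area(z-z')$ along $\partial$, because the other edges cancel.
So the sum is non-positive.
By Proposition~\ref{prop:local}, every term is zero and the triangles are isometric.
\end{proof}

\section{Coordinates on the closure of the length functions}\label{sec:coordinates}
Let $\widehat\calM$ be the closure of $\{\ell_\tau \mid \tau \in \calT\}$ in the space of real functions on the set of all arcs and curves.
It is a cone.
Every arc or curve is homotopic to a path in the inner edges, so its length is at most a constant times their total length.
Hence the set of $\mu \in \widehat\calM$ with $\sum \mu(e) = 1$, summing over the inner edges, is compact, and $\widehat\calM$ is the cone on it.
Define
\[ \Phi \from \widehat\calM \to H, \qquad \Phi(\mu) = \big([\mu|_{\text{inner edges}}],\ \mu(\partial)\big). \]
In this section, we prove that $\Phi$ is a homeomorphism.

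A flat model assigns a length to each arc or curve $\gamma$, as follows.
An edge of $T$ has its given length.
Otherwise, put $\gamma$ in minimal position with respect to $T$, and choose a point on the relevant edge for each crossing.
Add up the distances in the triangles between consecutive points, starting and ending at vertices if $\gamma$ is an arc.
Then minimise over the choices.

\begin{lemma}\label{lem:model}
Let $\mu \in \widehat\calM$, let $P = \mu(\partial)$, and let $R > 2\mu(e_0)$.
There is a flat model with length function $\mu$ in which $e_+$ and $e_-$ have lengths $R$ and $R-P$.
At each marked point, some triangle of this model has a tail of length zero.
\end{lemma}
\begin{proof}
First suppose that $\mu = \ell_\tau$ and that no three marked points are collinear.
Lift $e_0$ to a geodesic $[x,gx]$ in $X_\tau$, where $g$ is a deck transformation representing $\partial$ counterclockwise.
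The boundary of the convex hull lifts to a geodesic line, along which $g$ translates by $P \leq \mu(e_0)$.
As $e_0$ is maximal, $[x,gx]$ shares a segment with this line.
Following $[x,gx]$ to this segment and continuing along the line gives a geodesic ray.
Let $\tilde y$ be its point at distance $R$ from $x$.
Then $g^{-1}\tilde y$ also lies on the ray, so $d(gx,\tilde y) = R-P$.
Use $\tilde y$ as a lift of $y$, and replace the lifted edges of $T$ by geodesics.

Two sides of a geodesic triangle share an initial segment and are otherwise disjoint.
If the triangle is not a tripod, then what remains after removing the tails bounds a flat disc.
This disc has three corners, and all its other boundary angles are at least $\pi$.
By Gauss--Bonnet, the sides turn through less than $\pi$ in total, and the disc projects to a pseudo-triangle in $\C$ (compare the geodesic triangles in \cite{rss}).
It has at most $N+1$ vertices.
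We thus obtain a flat model, developed by the projection $X_\tau \to \C$.
The lifted edges crossed by a lift of $\gamma$ separate its ends, so the geodesic representative meets them in order.
Hence the length function of the model is $\ell_\tau$.

At a marked point, the angles between consecutive edges, measured in $X_\tau$, add up to $2\pi$.
So one of them is at least a constant $\alpha \in (0,\pi]$ that depends only on $T$.
By the CAT(0) inequality, the points at distance $t$ along these two edges are at least $2t\sin(\alpha/2)$ apart.

A general $\mu$ is a limit of such $\ell_\tau$.
The side lengths and the numbers of vertices of the polygons are bounded.
After translating and passing to a subsequence, the developments converge along the edges, and each triangle converges, with its length metric, to a tailed triangle.
(A corner may close up and lengthen its tail, or a polygon may collapse to a tripod.)
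The convex hulls converge to a convex polygon.
The limit is a flat model with length function $\mu$.
The last estimate passes to the limit, and gives a tail of length zero at each marked point.
\end{proof}

\begin{lemma}\label{lem:tripods}
For $\mu \in \widehat\calM$ and a curve $c$, we have $\iota(\Phi(\mu),c) \leq \mu(c)$.
If all the triangles in the model of $\mu$ are tripods, then $\mu = \iota(\Phi(\mu),-)$.
\end{lemma}
\begin{proof}
Take points on the two sides at $A_i$, at distances $s$ and $t$ from $A_i$.
By the triangle inequality, they are at least $\max(|s-t|,\ s+t-2r_i)$ apart.
This is their distance in the tripod with the same side lengths.
If we replace every triangle by its tripod, then the length function becomes the intersection number with the lamination defined by the edge lengths.
This lamination is $\Phi(\mu)$, together with some leaves parallel to $\partial$ or to marked points.
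These leaves miss all curves, so the inequality follows.
If the triangles were already tripods, then the tails of length zero show that there are no leaves around marked points.
This gives the second assertion.
\end{proof}

\begin{proposition}\label{prop:injective}
The map $\Phi$ is a closed embedding.
\end{proposition}
\begin{proof}
Suppose $\Phi(\mu) = \Phi(\mu')$.
Then $\mu(\partial) = \mu'(\partial)$, and $\mu(e) - \mu'(e) = w_q + w_{q'}$ for each inner edge $e = qq'$.
Take models of $\mu$ and $\mu'$.
If $w_q > 0$, lengthen all the tails at $q$ in the second model by $w_q$, making the development constant on the new parts.
If $w_q < 0$, do the same in the first model with $-w_q$.
The results are again flat models.
For suitable choices of $R$, they have the same edge lengths.
By Theorem~\ref{thm:rigidity}, their triangles are isometric.

If $w_q \neq 0$, then one model has all its tails at $q$ of positive length, and the other has one of length zero.
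So $w = 0$.
The original models therefore have isometric triangles, and $\mu = \mu'$.

Finally, $\Phi$ is continuous and homogeneous, and by injectivity it vanishes only at $0$.
Since $\widehat\calM$ is a cone on a compact set, $\Phi$ is proper.
\end{proof}

To prove surjectivity, we need to know how configurations degenerate.

\begin{lemma}[Cluster lemma]\label{lem:cluster}
Let $\mu \in \widehat\calM$ with $\mu(\partial) > 0$.
There are disjoint discs $D_1, \dots, D_r$ in $D$, with $r \geq 2$, that partition the marked points, and a marked configuration $\bar\tau$ of the $r$ points obtained by collapsing these discs, with the following property.
If $\gamma$ meets the circles $\partial D_j$ minimally, then $\mu(\gamma)$ is a sum of non-negative contributions from its pieces.
A piece outside the discs contributes its $\bar\tau$-length.
The contribution of a piece inside $D_j$ depends only on its isotopy class, with ends free to slide along $\partial D_j$.
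It is zero for $\partial D_j$ itself, and for every piece if $D_j$ contains only one marked point.
\end{lemma}
\begin{proof}
Write $\mu = \lim\ell_{\tau_k}$.
The perimeters are bounded.
After rigid motions and passage to a subsequence, each marked point converges in $\C$.
There are $r \geq 2$ distinct limits, because $\mu(\partial) > 0$.
Choose round discs about the limits, of radius $\epsilon_k \to 0$, containing the marked points that converge to their centres.

A taut inner edge has bounded length, so it contains a bounded number of segments joining different discs.
Thus the inner edges can be drawn to cross the round circles a bounded number of times, and their outer pieces have bounded length.
This leaves finitely many possibilities for the preimages of the discs in $D$, and for the marking of their complement.
Pass to a subsequence on which these are constant.
We obtain the $D_j$ and $\bar\tau$.
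Represent $\tau_k$ by maps that carry the $D_j$ to the round discs and converge outside them, and fix a base point on each $\partial D_j$.

Every lifted circle crossed by a lift of $\gamma$ separates its ends, and so is crossed by the geodesic representative.
Cut the geodesic at these crossings.
The outer parts converge to the taut outer pieces for $\bar\tau$.
In particular, they reach the lifted circles within a bounded number of turns of fixed lifts of the base points.
A turn costs $2\pi\epsilon_k$.
So, up to $o(1)$, the length $\ell_{\tau_k}(\gamma)$ is the sum of the $\bar\tau$-lengths of the outer pieces and the $\tau_k$-lengths of the inner pieces with ends at the base points.
Sliding the ends of an inner piece by a fixed amount changes its length by $o(1)$.
Along a diagonal subsequence, the lengths of all inner pieces converge.
Their limits are the required contributions.
\end{proof}

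We call the $D_j$ the \emph{clusters} of $\mu$.
Outer pieces have positive length.
So the clusters with at least two marked points are exactly the maximal discs bounded by curves on which $\mu$ vanishes.
If there are none, then $\mu = \ell_{\bar\tau}$.

\begin{theorem}\label{thm:coordinates}
The map $\Phi \from \widehat\calM \to H$ is a homeomorphism.
The map $\tau \mapsto \ell_\tau$ embeds $\calT$ as an open subset of $\widehat\calM$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:lengths} and Proposition~\ref{prop:injective}, the map $\tau \mapsto \Phi(\ell_\tau)$ is a continuous injection of $\calT$ into the interior of $H$.
Both have dimension $2N-3$.
By invariance of domain, it is an open embedding.
Call its image $U$.

If $\mu \in \widehat\calM$ is not of the form $\ell_\tau$, then it vanishes on a curve: either on $\partial$ or, by the cluster lemma, on some $\partial D_j$.
By Lemma~\ref{lem:tripods}, $\Phi(\mu)$ does not lie in $G$.
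So $U \cap G = \Phi(\widehat\calM) \cap G$, and this set is both open and closed in $G$.
It is non-empty because $G$ is dense.
As $G$ is connected, the closed set $\Phi(\widehat\calM)$ contains $G$, and hence equals $H$.
\end{proof}

\section{Applications}\label{sec:applications}
We now return to spherical objects.
Let $\pi \from \widehat\calM \to \R^\calS$ be the restriction map, and let $\calM$ be its image.
Let $e_1,e_2$ be the other two sides of the inner triangle on $e_0$.
Since $\mu(e_0) \leq \mu(e_1) + \mu(e_2)$, the values of $\mu$ on finitely many elements of $\calS$ bound its values on all inner edges.
So $\pi$ is proper, and Proposition~\ref{prop:mass} gives
\[ \overline M = (\calM \setminus 0)/\R_{>0}. \]

The map $\pi$ is not injective, for the following reason.
Call a curve $c$ \emph{large} if it encloses exactly $N-1$ marked points.
Outside $c$, there is a unique essential path $\alpha_c$ with both ends on $\partial D$, and a unique maximal loop $e_c$.
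Every maximal loop is $e_c$ for a unique $c$.
By inspecting the pieces of $\gamma$ outside $c$, we see that
\begin{equation}\label{eqn:trade}
\iota(\alpha_c,\gamma) - \iota(c,\gamma) =
\begin{cases}
2 & \text{if $\gamma = \partial$ or $\gamma = e_c$,}\\
0 & \text{otherwise.}
\end{cases}
\end{equation}
For a compact lamination $\lambda$ supported strictly inside $c$, and $\rho > 0$, consider the segment
\[ \{\lambda + (\rho-L)c + L\alpha_c \mid 0 \leq L \leq \rho\} \subset H. \]
We call it an \emph{invisible segment}.
Distinct large curves intersect, so distinct invisible segments are disjoint.

\begin{lemma}\label{lem:laminations}
If $\xi \in H$ is compact or lies on an invisible segment, then $\Phi^{-1}(\xi) = \iota(\xi,-)$.
\end{lemma}
\begin{proof}
Let $L \geq 0$ be the weight of $\alpha_c$ in $\xi$.
Choose edge weights on $T$ representing $\xi$, and take every triangle to be a tripod.
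Develop the tripods to the interval $[0,L]$, by recording the position across the band of leaves parallel to $\alpha_c$.
The development is constant on either side of this band.
Along $\partial$, it runs across $[0,L]$ and back at unit speed.
So we have a flat model.
After lengthening tails as in Proposition~\ref{prop:injective}, we may compare it with the model of $\Phi^{-1}(\xi)$.
By Theorem~\ref{thm:rigidity}, the latter consists of tripods.
Now apply Lemma~\ref{lem:tripods}.
\end{proof}

\begin{proposition}\label{prop:fibres}
Distinct points $\mu,\mu' \in \widehat\calM$ agree on $\calS$ if and only if $\Phi(\mu)$ and $\Phi(\mu')$ lie on the same invisible segment.
\end{proposition}
\begin{proof}
One direction follows from Lemma~\ref{lem:laminations} and \eqref{eqn:trade}.
For the other, suppose that $\mu$ and $\mu'$ agree on $\calS$.
The estimate \eqref{eqn:twist} passes to limits, so they agree on all curves other than $\partial$.

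First suppose that they vanish on a large curve $c$.
By Lemma~\ref{lem:tripods}, the laminations $\Phi(\mu)$ and $\Phi(\mu')$ do not cross $c$.
So they have the form $\kappa + L\alpha_c$ and $\kappa' + L'\alpha_c$, with $\kappa$ and $\kappa'$ compact.
By Lemma~\ref{lem:laminations} and \eqref{eqn:trade}, the compact laminations $\kappa + Lc$ and $\kappa' + L'c$ agree on $\calS$, and hence are equal.
Thus $\Phi(\mu)$ and $\Phi(\mu')$ lie on the same invisible segment.

Now suppose that they vanish on no large curve.
We show that $\mu = \mu'$.
If both vanish on $\partial$, then they are given by compact laminations, and we are done.
So assume $\mu(\partial) > 0$, and let $D_1, \dots, D_r$ and $\bar\tau$ be as in the cluster lemma.

We claim that $\mu'(\partial) > 0$, and that $\mu'$ has the same clusters and the same $\bar\tau$.
Suppose $r \geq 3$.
Then $\mu$ is bounded away from zero on the non-peripheral curves in the complement of the clusters.
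A compact lamination that does not cross the $\partial D_j$ has arbitrarily small intersection with such curves.
So $\mu'(\partial) > 0$.
The clusters are the same, since they are determined by the curves of length zero.
For an arc $a$ joining two different clusters, we have $\ell_{\bar\tau}(a) = \mu(c_a)/2$, where $c_a$ surrounds $a$ and the two clusters.
So $\bar\tau$ is the same by Lemma~\ref{lem:lengths}.

Suppose $r = 2$.
Then each cluster has at least two marked points, and $\bar\tau$ is a segment of length $L = \mu(\partial)/2$.
Choose disjoint paths $a_0,a_1$ from two marked points of $D_1$ to $\partial D_1$, and similarly $b_0,b_1$ in $D_2$.
Let $\gamma_1 \in \calS$ join $a_0$ to $a_1$ by going around $D_2$, and let $\gamma_2 \in \calS$ join $b_0$ to $b_1$ by going around $D_1$.
Let $\delta_j \in \calS$ join $a_j$ directly to $b_j$.
The inner contributions cancel in the combination
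\[ \mu(\gamma_1) + \mu(\gamma_2) - \mu(\delta_0) - \mu(\delta_1) = 2L. \]
The same combination is zero for a compact lamination that does not cross the $\partial D_j$.
So $\mu'(\partial) > 0$.
As before, the clusters are the same, and the displayed formula shows that $L$ is the same.
This proves the claim.
In particular, $\mu(\partial) = \mu'(\partial)$.

Next, we find a maximal loop $e$ with $\mu(e) = \mu'(e)$.
If some cluster has only one marked point, take a maximal loop at that point avoiding the other clusters.
Its length is determined by $\bar\tau$.
Otherwise, choose $a_0,a_1$ in $D_1$ as above, and a path $\omega$ from $\partial D_1$ to itself that goes around all the other clusters.
Let $e$ be the maximal loop that goes out along $a_0$, follows $\omega$, and returns along $a_0$.
Let $\gamma \in \calS$ do the same but return along $a_1$.
Let $\delta_0,\delta_1 \in \calS$ start along $a_0,a_1$ and have a common continuation to a marked point in $D_2$.
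By the cluster lemma, we have
\[ \mu(e) = \mu(\gamma) + \mu(\delta_0) - \mu(\delta_1), \]
and likewise for $\mu'$.

The results of Section~\ref{sec:coordinates} hold for every choice of $T$.
Choose $T$ with $e_0 = e$.
Then $\mu$ and $\mu'$ agree on $\partial$ and on all inner edges, so $\mu = \mu'$ by Proposition~\ref{prop:injective}.
\end{proof}

Thus $\calM$ is obtained from $H$ by collapsing each invisible segment to a point.
We show that this does not change the topology.

\begin{proposition}\label{prop:collapse}
There is a homeomorphism $\calM \to H$ that commutes with scaling and carries the functions $\iota(\lambda,-)$, for compact $\lambda$, onto the boundary of $H$.
\end{proposition}
\begin{proof}
We first make all the invisible segments vertical, that is, parallel to the factor $\R_{\geq 0}$ of $H$.
Let $\eta \in E$ be the class of the indicator function of $e_0$.
For $x \in E$, let $\varphi(x)$ be the intersection number of the compact lamination $(x,0)$ with $e_0$.
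If $\ell$ represents $x$, then $\varphi(x)$ is $\ell(e_0)$ minus twice the least width of a corner at $p$.
Explicitly,
\[ \varphi(x) = \max\big(|\ell(e_1) - \ell(e_2)|,\ \ell(e_0) - 2k\big), \]
where $k$ is the least width of a corner at $p$ in the inner triangles not adjacent to $e_0$.
So $\varphi(x + t\eta)$ is non-decreasing in $t$.
It follows that
\[ \Psi(x,P) = \big(x - \max(P - \varphi(x),\,0)\,\eta,\ P\big) \]
is a homogeneous homeomorphism of $H$ that fixes its boundary.

Consider an invisible segment with data $c$, $\lambda$, $\rho$.
Along it we have $P = 2L \leq 2\rho$.
Suppose $e_c \neq e_0$.
Then $x$ is constant along the segment, by \eqref{eqn:trade}.
The curve $c$ crosses $e_0$ at least twice, so $\varphi(x) \geq 2\rho \geq P$.
Hence $\Psi$ fixes this vertical segment.
Suppose instead that $e_c = e_0$.
At $L = 0$ we have $\ell(e_0) = 0$, and so $\ell(e_1) = \ell(e_2)$; we also have $k \geq \rho$.
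Along the segment, the only inner edge whose weight changes is $e_0$, which has weight $2L$.
Therefore $\varphi = 0$ along the segment, and $\Psi$ makes it vertical.

Let $K$ be the image under $\Psi$ of the union of the boundary of $H$ and the invisible segments.
By Proposition~\ref{prop:fibres}, this union corresponds to the points of $\widehat\calM$ that agree on $\calS$ with a compact lamination.
Since $\pi$ is proper, $K$ is a closed cone.
It meets each vertical ray in a compact initial segment, and meets the ray over $0$ only at $0$.
Set
\[ Q(x,P) = \Big(\int_0^P \dist\big((x,s),K\big)\,ds\Big)^{1/2}, \]
using any norm on $E \times \R$.
This function is continuous and homogeneous of degree one.
On each vertical ray, it is zero on $K$ and then increases strictly to infinity.
So $(x,P) \mapsto (x,Q(x,P))$ is a proper surjection from $H$ to itself, which collapses exactly the vertical segments of $K$.
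Its composite with $\Psi \circ \Phi$ is a proper surjection $\widehat\calM \to H$ with the same fibres as $\pi$.
It therefore induces the required homeomorphism.
\end{proof}

\begin{corollary}[Theorem~\ref{thm:ball}]\label{cor:ball}
The map $m$ is a homeomorphism onto $M$, and $\overline M$ is a closed ball of dimension $2n-2$.
Its boundary sphere is the space of projective compact laminations, and is the closure of $\homb(S)$.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:collapse}, $\overline M$ is homeomorphic to $(H \setminus 0)/\R_{>0}$, which is a closed hemisphere of dimension $2N-4 = 2n-2$.
Its boundary consists of the compact laminations.
We have $\homb(Y_a) = \iota(c_a,-)$, and the $c_a$ are projectively dense among the compact laminations.

By Proposition~\ref{prop:fibres}, the proper map $\pi$ is a homeomorphism over the interior of the half-space $\calM$.
The function $\ell_\tau$ is positive on every curve, so it is not a compact lamination and does not lie on an invisible segment.
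By Theorem~\ref{thm:coordinates}, $\calT$ therefore embeds as an open subset of this interior.
Now divide by scaling.
\end{proof}

\begin{corollary}[Theorem~\ref{thm:slits}]\label{cor:slits}
The set $M$ is open and dense in the interior of $\overline M$.
The other interior points correspond bijectively to the rays of those $\mu \in \widehat\calM$ with $\mu(\partial) > 0$ whose largest cluster has between $2$ and $N-2$ marked points.
Such points exist if and only if $n \geq 3$.
\end{corollary}
\begin{proof}
We have just seen that $M$ is open in the interior, and it is dense by definition.
The interior of $\calM$ corresponds bijectively to those $\mu$ with $\mu(\partial) > 0$ that do not lie on an invisible segment.
By Lemmas~\ref{lem:tripods} and~\ref{lem:laminations}, these are the $\mu$ with $\mu(\partial) > 0$ that vanish on no large curve.
Equivalently, every cluster has at most $N-2$ marked points.
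Such a $\mu$ comes from $\calT$ exactly when every cluster has one marked point.
If $N = 3$, there are no other possibilities.
If $N \geq 4$, we obtain another by letting two marked points collide along a straight segment while the rest stay fixed.
\end{proof}

\begin{remark}[The extra interior points]
Here is an informal reason why these limits are interior.
Let two marked points approach each other to distance $\epsilon$ while twisting $k$ times around each other, with $|k|\epsilon$ tending to a positive number.
The limiting masses record this number but not the sign of $k$.
So the limit is approached from two sides, and lies on a slit in the ball.
For $n = 2$, every such slit is an invisible segment and collapses to a point of the boundary circle, in agreement with the disc found in \cite{bdl:thurston}.
\end{remark}

\end{document}
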